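# Cutoff for Every Projection of a Conjugacy Class Walk on a Group of Lie Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random walk driven by a conjugacy class of a group induces a walk on each homogeneous space of the group. For finite simple groups of Lie type, cutoff has been established for a few such spaces, by diagonalising each separately. We treat them all at once. For every such group, every class and every subgroup, the cutoff window is bounded by an absolute constant. For classical groups, the mixing time depends on the class only through its support, up to a bounded number of steps. We also determine the limit profile on the unitary, symplectic and orthogonal groups. The method is to lift the walk twice, first to the group and then to a space of matrices, where Fourier analysis with multiplicities applies.

*Keywords:* cutoff, limit profile, projections of random walks, homogeneous space, finite classical groups, Wall form

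*MSC 2020 subject classifications:* 20C33, 20G40; 60B15, 60J10

**Table of Contents**

1. Introduction
2. Fourier Analysis of Triangular Matrices
3. Preliminaries for the Classical Groups
4. Limit Profile on the Group
5. Cutoff for the Projections

## 1 Introduction

Conjugacy class walks on the symmetric group are understood in detail. Diaconis and Shahshahani [DS81] proved cutoff for random transpositions, Teyssier [Tey20] found the profile, and large families of classes are covered by [OTT25, Tey26]. Some projections are understood too. Nestoridi and Olesker-Taylor [NO22] found the profile when only $k$ cards are followed, and Shen [She26] did so for repeated cards.

Less is known in Lie type. Hildebrand [Hil92] proved cutoff for random transvections on $\mathrm{SL}_n(q)$. Larsen and Tiep [LT24] found the order of the mixing time for every class, and Olesker-Taylor, Teyssier and Thévenin [OTT25, §1.2] ask for cutoff results in that setting. Among homogeneous spaces, cutoff is known for classical distance-regular graphs [Bel98] and for the space of symplectic forms [He20]. Diaconis, Ram and Simper [DRS23] analyse transvections on the double cosets of a Borel subgroup.

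These results on homogeneous spaces rest on explicit diagonalisation, which is unavailable for a general subgroup. Nor does cutoff pass from a group to its quotients, which may mix much earlier. We settle the cutoff problem for all classes and all homogeneous spaces of the simple groups of Lie type.

### 1.1 Projected Class Walks and Mixing Times

**Definition A (Projected Class Walk).** Let $H$ be a finite group, $\mathcal C$ a conjugacy class and $K\le H$. The *projected class walk* on $X=H/K$ is $Z_t=g_t\cdots g_1K$, where the $g_i$ are independent and uniform on $\mathcal C$. Write $d_X(t)$ for the total variation distance between the law of $Z_t$ and the uniform law on $X$, and set
$$t_{\rm mix}(\varepsilon)=\min\{t: d_X(t)\le\varepsilon\},\qquad t_{\rm mix}=t_{\rm mix}(1/4).$$

The distance is non-increasing in $t$. By conjugacy invariance, it is the same from every starting point. A sequence of walks has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1)$.

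Throughout, $c,C>0$ and all implicit constants are absolute. They may change from line to line.

### 1.2 Cutoff on Every Homogeneous Space

**Theorem A (Bounded Window).** *Let $H$ be a finite simple group of Lie type, $\mathcal C$ a non-trivial class and $K$ any subgroup. Then*
$$\bigl(1-d_X(t)\bigr)\,d_X(t+\tau)\le Ce^{-c\tau}\qquad\text{for all integers }t,\tau\ge0.$$
*Consequently, $t_{\rm mix}(\varepsilon)-t_{\rm mix}(1-\varepsilon)\le C\log(1/\varepsilon)$ for $\varepsilon\in(0,\frac12]$. Every sequence of such walks with $t_{\rm mix}\to\infty$ has cutoff, with a window of bounded length.*

Since $Z_t$ takes at most $|\mathcal C|^t$ values, the last hypothesis holds whenever $\log|X|/\log|\mathcal C|\to\infty$.

Suppose that $H$ is classical, with natural module of dimension $n$. The *support* of $\mathcal C$ is the codimension of the largest eigenspace, over the algebraic closure, of a matrix representing an element of $\mathcal C$.

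**Theorem B (Only the Support Matters).** *Let $H$ be a finite simple classical group and $K\le H$. There is $r_X\in[0,2n]$, depending only on $X=H/K$, such that every non-trivial class, of support $s$, satisfies*
$$|t_{\rm mix}-r_X/s|\le C.$$

**Remark.** We have no formula for $r_X$ for a general $K$. The proof of Theorem A does not locate the mixing time. It shows instead that the walk forgets, within a bounded number of steps, any event of probability bounded below. This holds even long before equilibrium; see Proposition 5.1.

### 1.3 Limit Profile for the Groups Preserving a Form

For the walk on the group itself, we can describe the inside of the window.

**Definition B (Profile).** Let $G^\circ$ be $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$ or $\Omega_n(q)$, the last for a quadratic form of any type. Respectively, let $\mathfrak s_k$ be the space of $k\times k$ skew-Hermitian matrices over $\mathbb F_{q^2}$, symmetric matrices over $\mathbb F_q$, or alternating matrices over $\mathbb F_q$. Let $Q$ be the size of this field, and put $\gamma_k=\prod_{l=1}^k(1-Q^{-l})$. Fix $b\in\mathbb Z$.

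- Sample $i\ge\max(0,-b)$ with probability $Q^{-i(i+b)}\gamma_\infty/(\gamma_i\gamma_{i+b})$. Then sample $S$ uniformly from $\mathfrak s_{i+b}$. Let $j$ be its nullity and $S_1$ its non-degenerate part. Let $p_b$ be the law of $i+j$.
- Let $p_b^\infty$ be the law on $k\ge0$ proportional to $1/(\gamma_k|\mathfrak s_k|)$. In the orthogonal case, restrict it to $k\equiv b \pmod 2$.
- In the symplectic case with $q$ odd, add a second coordinate to both laws. For $p_b$ it is the quadratic character of $(-1)^j\det S_1$. For $p_b^\infty$ it is an independent uniform sign.

Set $\Psi(b)=d_{\rm TV}(p_b,p_b^\infty)$.

**Theorem C (Limit Profile).** *Let $G^\circ$ be as in Definition B, and take a class of $G^\circ$ of support $s$ with $1\le s\le cn$. If $|ts-n|\le n/10$, then*
$$|d_{G^\circ}(t)-\Psi(ts-n)|\le Cq^{-cn}.$$
*Moreover, $\Psi(b)\le Cq^{-b/4}$ for $b\ge6$, and $1-\Psi(b)\le Cq^{-b(b+1)/2}$ for $b<0$.*

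**Remark.** The law $p_b^\infty$ describes the dimension of the fixed space of a uniform element, as found by Rudvalis and Shinoda; see [FS16]. The extra sign is a discriminant, and it affects the answer. For symplectic groups, $\Psi(0)\to\frac12$ as $q\to\infty$ through odd values.

### 1.4 Approximation Lemma for Congruence Classes

Our starting point is the idea of [NO22], which builds on [Tey20]. One lifts a projected walk to a group, at the price of averaging over a subgroup. The Fourier transform of that average is a projection of rank $m_\rho$, and this multiplicity weights the error term. We need a version in which conjugation is replaced by congruence.

For a subgroup $U$ and a unitary irreducible representation (*irrep*) $\rho$ of dimension $d_\rho$, write
$$\Pi_U=|U|^{-1}\sum_{V\in U}\rho(V),\qquad m_\rho=\operatorname{rank}\Pi_U.$$

**Lemma D (Approximation Lemma).** *Let $\Gamma$ be a finite group with an anti-automorphism $*$. Let $U\le[\Gamma,\Gamma]$, and let $D\in\Gamma$ normalise $U$. Let $\Gamma_0$ be generated by $[\Gamma,\Gamma]$ and the elements $P^*P$. If $P\sim\operatorname{Unif}(\Gamma)$ and $V\sim\operatorname{Unif}(U)$ are independent, then*
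$$4\,d_{\rm TV}\bigl(P^*DVP,\ \operatorname{Unif}(D\Gamma_0)\bigr)^2\le\sum_{\rho:\,d_\rho>1}m_\rho\operatorname{Tr}(\Pi_U\Pi_{U^*}).$$

The link with class walks is Wall's parametrisation of isometries by forms [Wal63]. It turns a product of conjugates into a block triangular matrix, defined up to congruence. Lemma D shows that this matrix may be replaced by a uniform one. After that replacement, both the profile and the loss of memory are questions of linear algebra.

## 2 Fourier Analysis of Triangular Matrices

### 2.1 The Approximation Lemma

**Proof of Lemma D.** We compare Fourier coefficients. If $\rho$ is one-dimensional, then $P\mapsto\rho(P^*P)$ is a character. So both laws have coefficient $\rho(D)$ if $\rho$ is trivial on $\Gamma_0$, and $0$ otherwise.

Let $d_\rho>1$. The uniform law on $D\Gamma_0$ has coefficient $0$. Put
$$Y=\rho(D)\Pi_U=\Pi_U\rho(D)\Pi_U,\qquad \rho'(P)=\rho(P^*)^{-1}.$$
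The other law has coefficient $\mathbb E[\rho'(P)^{-1}Y\rho(P)]$. This is the Hilbert–Schmidt projection of $Y$ onto the intertwiners from $\rho$ to $\rho'$.

By Schur's lemma, that space is zero or is spanned by a unitary $T$. In the second case, the projection has squared norm $|\operatorname{Tr}(T^{-1}Y)|^2/d_\rho$. Since $T\Pi_U=\Pi_{U^*}T$,
$$|\operatorname{Tr}(T^{-1}Y)|^2=|\operatorname{Tr}(T^{-1}\Pi_{U^*}\Pi_U\rho(D))|^2\le m_\rho\|\Pi_{U^*}\Pi_U\|_{\rm HS}^2=m_\rho\operatorname{Tr}(\Pi_U\Pi_{U^*}).$$
Cauchy–Schwarz and Plancherel's formula complete the proof. ∎

### 2.2 Control of the Error Term

Let $F$ be a field of size $Q$ and $\Gamma=\mathrm{GL}_r(F)$. The *true level* of an irrep is the least $j$ for which it occurs in the functions on $\operatorname{Hom}(F^j,F^r)$. Its *level* is the least true level among its twists by one-dimensional characters. Guralnick, Larsen and Tiep [GLT20, §1] prove that an irrep of level $j$ satisfies
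$$d_\rho\ge Q^{j(r-j)},\qquad\text{and}\qquad d_\rho>Q^{r^2/4-2}\ \text{ if }j\ge r/2.\tag{2.1}$$

**Proposition 2.1 (Error Term).** *Let $r\ge C$, and write $r=s_1+\dots+s_t$ with $1\le s_i\le r/500$. Let $U$ and $U^-$ be the corresponding groups of block upper and block lower unitriangular matrices. Then*
$$\sum_{\rho:\,d_\rho>1}m_\rho\operatorname{Tr}(\Pi_U\Pi_{U^-})\le Q^{-r/8}.$$

We treat the low levels first, in two lemmas.

**Lemma 2.2 (Multiplicities).** *The sum of $m_\rho$ over the irreps of true level $j$ is at most $(r+1)^jQ^{j^2+jr/500}$.*

**Proof.** The sum is at most the number of $U$-orbits on $\operatorname{Hom}(F^j,F^r)$. Write $x=(x_1,\dots,x_t)$ in blocks, and put $A_i=\bigcap_{l>i}\ker x_l$.

The orbit of $x$ is determined by the flag $A_0\subseteq\dots\subseteq A_t=F^j$ and the induced maps $x_i:A_i/A_{i-1}\to F^{s_i}$. Choosing an adapted basis shows that there are at most $Q^{j^2}(t+1)^j$ flags. Each carries at most $Q^{jr/500}$ systems of maps. ∎

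**Lemma 2.3 (Angles).** *In an irrep of true level $j\ge1$, we have $\|\Pi_U\Pi_{U^-}\|_{\rm op}\le Q^{3j^2-jr/6}$.*

**Proof.** Realise the irrep in $L^2$ of the uniform law on $\operatorname{Hom}(F^j,F^r)$. By minimality of $j$, its elements vanish on non-injective maps. For the same reason, they are orthogonal to any function of the restriction of $x$ to a proper subspace. Let $\phi$ and $\psi$ be unit vectors fixed by $U$ and $U^-$ respectively. We must bound $|\langle\phi,\psi\rangle|$.

Merge the blocks into two, of sizes $r_1,r_2\ge r/3$, and now write $x=(x_1,x_2)$. By invariance, $\phi$ depends only on $x_2$ and $x_1|_{\ker x_2}$. Likewise, $\psi$ depends only on $x_1$ and $x_2|_{\ker x_1}$.

Split the inner product over the cells $\{\ker x_1=A_1,\ \ker x_2=A_2\}$ with $A_1\cap A_2=0$. There are at most $Q^{2j^2}$ cells. Fix one, write $F^j=A_1\oplus A_2\oplus A_3$, and let $a_i=\dim A_i$. With $\zeta=(x_1|_{A_2},x_2|_{A_1})$, define
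$$\alpha(\zeta)=\mathbb E\bigl[\phi\,\mathbf 1\{\ker x_2=A_2\}\bigm|\zeta,\ x_2|_{A_2}=0\bigr],$$
$$\beta(\zeta)=\mathbb E\bigl[\psi\,\mathbf 1\{\ker x_1=A_1\}\bigm|\zeta,\ x_1|_{A_1}=0\bigr].$$
Under this conditioning, the first integrand depends only on $x_2|_{A_3}$ and the second only on $x_1|_{A_3}$. So the cell contributes $Q^{-a_1r_1-a_2r_2}\,\mathbb E[\alpha\bar\beta]$. By Jensen's inequality, $\|\beta\|_2\le Q^{a_1r_1/2}$.

The function $\alpha$ vanishes unless $x_2|_{A_1}$ is injective, so assume that it is. When $x_2|_{A_2}=0$, Möbius inversion on the lattice of subspaces gives
$$\mathbf 1\{\ker x_2=A_2\}=\sum_{W\le A_1\oplus A_3}(-1)^{\dim W}Q^{\binom{\dim W}2}\,\mathbf 1\{x_2|_W=0\}.$$
Terms with $W\cap A_1\ne0$ vanish. Terms with $A_1+A_2+W\ne F^j$ contribute nothing to $\alpha$, by the orthogonality noted above.

There remain $Q^{a_1a_3}$ subspaces $W$, each of dimension $a_3$. For each, the event $x_2|_W=0$ has conditional probability $Q^{-a_3r_2}$. Cauchy–Schwarz now gives
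$$\|\alpha\|_2\le Q^{j^2}Q^{(a_2-a_3)r_2/2}.$$
Hence the cell contributes at most $Q^{j^2-(a_1r_1+a_2r_2+a_3r_2)/2}\le Q^{j^2-jr/6}$. ∎

**Proof of Proposition 2.1.** Twisting by a one-dimensional character changes neither projection, and there are fewer than $Q$ twists. Also, $\operatorname{Tr}(\Pi_U\Pi_{U^-})\le m_\rho\|\Pi_U\Pi_{U^-}\|_{\rm op}^2$. By the two lemmas, the levels $1\le j\le r/50$ contribute at most
$$\sum_{1\le j\le r/50}Q\,(r+1)^{2j}\,Q^{8j^2+jr/250-jr/3}\le\sum_{j\ge1}Q^{-jr/7}.$$

The remaining irreps have $d_\rho\ge Q^{r^2/100}$, by (2.1). The block diagonal subgroup has order at most $Q^{r^2/500}$, so the Bruhat decomposition gives
$$m_\rho^2\le|U\backslash\Gamma/U|\le r!\,Q^{2r^2/500}.$$
As $U\cap U^-=1$, computing in the regular representation gives
$$\sum_\rho d_\rho\operatorname{Tr}(\Pi_U\Pi_{U^-})=|\Gamma|/|U|^2\le Q^{r^2/500}.$$
All terms of this sum are non-negative. So the remaining irreps contribute at most $\sqrt{r!}\,Q^{2r^2/500-r^2/100}\le Q^{-r^2/200}$. ∎

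## 3 Preliminaries for the Classical Groups

### 3.1 Class Walks as Products of Pairs

We handle the four families together.

| type | $R$ | $\eta$ | $\mathfrak s_r$ | $G$ | $G^\circ$ |
|---|---|---|---|---|---|
| L | $\mathbb F_q\times\mathbb F_q$ | $+1$ | $S^*=-S$ | $\mathrm{GL}_n(q)$ | $\mathrm{SL}_n(q)$ |
| U | $\mathbb F_{q^2}$ | $+1$ | $S^*=-S$ | $\mathrm{GU}_n(q)$ | $\mathrm{SU}_n(q)$ |
| Sp | $\mathbb F_q$ | $-1$ | symmetric | $\mathrm{Sp}_n(q)$ | $\mathrm{Sp}_n(q)$ |
| O | $\mathbb F_q$ | $+1$ | alternating | $\mathrm O_n(q)$ | $\Omega_n(q)$ |

The ring $R$ carries an involution $x\mapsto\bar x$: the swap in type L, the Frobenius map in type U, and the identity otherwise. Write $*$ for conjugate transpose, $Q=|R|$ and $N=\{x\bar x:x\in R^\times\}$. The index of $N$ in $R^\times$ is at most $q+1$. In type O, $n$ is even when $q$ is even; the omitted groups are isomorphic to symplectic ones.

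In type L, a matrix has two components over $F=\mathbb F_q$. Its *rank* is that of the first component, and it is *injective* if both components are. In the other types, $F=R$.

Write $\equiv$ for congruence of $r\times r$ matrices modulo $\mathfrak s_r$. We use the following facts freely.

- Every square matrix satisfies $Y\equiv\eta Y^*$.
- The spaces $\mathfrak s_r$ are stable under $S\mapsto P^*SP$.
- A block matrix lies in $\mathfrak s_{r+s}$ exactly when its diagonal blocks lie in $\mathfrak s_r$ and $\mathfrak s_s$, and $S_{21}=-\eta S_{12}^*$. In particular, $|\mathfrak s_{r+s}|=|\mathfrak s_r||\mathfrak s_s|Q^{rs}$.

Fix an $n\times n$ matrix $B$ such that $J=B+\eta B^*$ is invertible. Then $G=\{g:g^*Bg\equiv B\}$. In type L, $G$ is identified with $\mathrm{GL}_n(q)$ through the first component.

**Definition 3.1 (Pairs).** A *pair of size $r$* is $(u,M)\in R^{n\times r}\times R^{r\times r}$ with $M\equiv u^*Bu$. The set $\mathcal P_r$ of pairs has $Q^{nr}|\mathfrak s_r|$ elements. A *base change* is a map $(u,M)\mapsto(uP,P^*MP)$ with $P\in\mathrm{GL}_r(R)$. If $M$ is invertible, set
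$$g(u,M)=1-uM^{-1}u^*J.$$
The *product* of two pairs is
$$(u_1,M_1)(u_2,M_2)=\left((u_1\ u_2),\ \begin{pmatrix}M_1&u_1^*Ju_2\\0&M_2\end{pmatrix}\right).$$

Every pair satisfies $M+\eta M^*=u^*Ju$. The product of two pairs is a pair, and every pair with $M$ block upper triangular is uniquely such a product. The next lemma is Wall's parametrisation [Wal63], with $u$ allowed to have a kernel.

**Lemma 3.2.**

1. *The matrix $g(u,M)$ lies in $G$ and is unchanged by base change. Also, $hg(u,M)h^{-1}=g(hu,M)$ for $h\in G$.*
2. *The map $g$ sends products of pairs to products in $G$.*
3. *If $y\in G$ and $\operatorname{rank}(y-1)=s$, then $y=g(u,M)$ for a pair of size $s$ with $u$ injective. This pair is unique up to base change.*

**Proof.** If $y=1-ua$ and $Ma=u^*J$, then
$$y^*By-B\equiv-a^*u^*J+a^*u^*Bua=a^*(u^*Bu-M)a.\tag{3.1}$$
This shows that $g(u,M)\in G$. The rest of (1) is immediate, and (2) follows by inverting the block matrix.

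For (3), write $1-y=ua$ with $u$ injective and $a$ surjective. As $y$ is an isometry, $\ker a=\ker u^*J$. So there is a unique invertible $M$ with $Ma=u^*J$. Then (3.1) forces $M\equiv u^*Bu$. ∎

We call the matrix $M$ in (3) a *Wall matrix* of $y$, and put $w(y)=\det(M)N$. Sylvester's identity gives
$$\det g(u,M)=(-\eta)^r\,\overline{\det M}/\det M\qquad\text{for pairs of size }r.\tag{3.2}$$
In type O, the maps $y\mapsto\operatorname{rank}(y-1)\bmod2$ and $y\mapsto w(y)$ are the Dickson invariant and the spinor norm. They are homomorphisms with common kernel $G^\circ$ [Tay92, Chapter 11].

**Lemma 3.3.** *Let $n\ge C$, and let $g\in G^\circ$ have support $s\le n/4$. Then $g=\lambda y$, where $\lambda\in G$ is scalar and $\operatorname{rank}(y-1)=s$. The $G^\circ$-class of $g$ is $\lambda$ times the $G$-class of $y$.*

**Proof.** The largest eigenspace has dimension more than $n/2$. Its eigenvalue is therefore fixed by the Galois action and by the duality coming from the form, so it defines a scalar of $G$.

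The element $y$ fixes pointwise a non-degenerate subspace of dimension at least $n-2s$, and preserves its orthogonal complement. The isometry group of this subspace centralises $y$ and maps onto $G/G^\circ$. ∎

### 3.2 Equidistribution of Gram Matrices

For invertible $M$, its *pencil rank* is the minimum of $\operatorname{rank}(M+zM^*)$ over $z\in\bar F$. In type L, this is computed in the first component.

**Lemma 3.4.** *Let $M\in R^{m\times m}$, let $v$ be uniform on $R^{m\times s}$, and let $\ell\ge16s$. For every $D\in R^{s\times s}$, the following hold.*

1. *If $\operatorname{rank}(M+\eta M^*)\ge\ell$, then $\mathbb P(v^*Mv\equiv D)=(1+O(q^{-\ell/4}))\,|\mathfrak s_s|Q^{-s^2}$.*
2. *If $M$ is invertible with pencil rank at least $\ell$, then $\mathbb P(v^*Mv=D)=(1+O(q^{-\ell/4}))\,Q^{-s^2}$.*

**Proof.** Use additive Fourier inversion, with the pairing $\langle A,Y\rangle=\operatorname{Tr}_{R/\mathbb F_q}\operatorname{Tr}(AY)$. The $\mathbb F_q$-quadratic form $v\mapsto\langle A,v^*Mv\rangle$ has polar form given by
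$$L_A(v)=MvA+M^*vA^*.$$
Squaring its normalised Gauss sum shows that this sum has modulus at most $q^{-\operatorname{rank}(L_A)/2}$.

Let $a=\max(\operatorname{rank}A,\operatorname{rank}A^*)$. We claim that $\operatorname{rank}L_A\ge a\ell$.

In (1), only matrices $A$ that annihilate $\mathfrak s_s$ occur. These satisfy $A^*=\eta A$, so $L_A(v)=(M+\eta M^*)vA$, and the claim follows.

In (2), we may assume by symmetry that $\operatorname{rank}A=a$. Work over $\bar F$, and choose $Y,Y'$ with $YAY'=1_a$. Then
$$v_0\mapsto L_A(v_0Y)Y'=Mv_0+M^*v_0\,(YA^*Y')$$
has rank at most that of $L_A$. Triangularising $YA^*Y'$ makes this map block triangular, with $a$ diagonal blocks of the form $M+zM^*$. This proves the claim.

At most $Q^{2as}\le q^{a\ell/4}$ matrices $A$ have a given value of $a$. So the relative error is at most $\sum_{a\ge1}q^{-a\ell/4}$. ∎

**Corollary 3.5.** *Let $s\le n/16$ and $D\in R^{s\times s}$. The number of $u\in R^{n\times s}$ with $u^*Bu\equiv D$ is*
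$$(1+O(q^{-n/4}))\,Q^{ns-s^2}|\mathfrak s_s|.\tag{3.3}$$
*The proportion of these that are not injective is $O(q^{6s-n})$.*

**Proof.** The count is Lemma 3.4(1). Let $v\in R^s$ be an injective column. Complete it to a basis, and apply (3.3) to the other $s-1$ basis vectors. This shows that $uv$ takes any given value with probability $O(Q^{2s-n})$.

If $u$ is not injective, then some such $uv$ is not injective. There are at most $Q^s$ choices of $v$, and at most $2Q^nq^{-n}$ non-injective values. ∎

**Lemma 3.6.** *Let $C\le r\le2n$, and let $(u,M)$ be uniform on $\mathcal P_r$. The probability that $M$ is invertible with pencil rank less than $r/5$ is at most $q^{-cr^2}$.*

**Proof.** If $z\notin F$, then $z$ has a distinct Galois conjugate. For invertible $M$, the two kernels are independent and have equal dimension. So $M+zM^*$ has rank at least $r/2$.

Now fix $z\in F$ and put $h=\lfloor r/2\rfloor\le n$. Let $u_1$ and $u_2$ be the first and second groups of $h$ columns of $u$. The corresponding off-diagonal block of $M+zM^*$ is
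$$(1-\eta z)M_{12}+\eta z\,u_1^*Ju_2.$$
Recall that a uniform matrix over $F$ falls short of full rank by at least $l$ with probability $O(q^{-l^2})$.

If $z\ne\eta$, the block is uniform. If $z=\eta$, apply the rank estimate first to $u_1^*$, and then to $u_1^*Ju_2$ given $u_1$. In both cases, the block has rank at least $h/2\ge r/5$ outside an event of probability $O(q^{-h^2/16})$. A union bound over $z\in F$ finishes the proof. ∎

## 4 Limit Profile on the Group

For $\delta\in R^\times/N$, let $\omega_r$ be the proportion of $r\times r$ matrices with determinant in $\delta$. It does not depend on $\delta$, and
$$\omega_r=\frac{|\mathrm{GL}_r(R)|}{Q^{r^2}\,[R^\times:N]}\ge\frac1{20q},\qquad \frac{\omega_{r'}}{\omega_r}=1+O(q^{-r})\quad\text{for }r'\ge r.$$
Let $\lambda_r^\delta$ give mass $1/(\omega_r|\mathcal P_r|)$ to each pair with $\det M\in\delta$. Let $\nu_r^\delta$ be its image under $g$. We write $\|\cdot\|$ for the $\ell_1$ norm of a measure.

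**Skeleton of Proof of Theorem C.** Lemma 3.3 reduces the walk to a product $Y_t$ of uniform $G$-conjugates of an element $y$ with $\operatorname{rank}(y-1)=s$. The target is the uniform law on the coset $y^tG^\circ$.

Corollary 4.2 replaces the law of $Y_t$ by $\nu_{ts}^\delta$, where $\delta=w(y)^t$. Proposition 4.4 evaluates the distance from this measure to the target. Lemma 4.5 gives the tail bounds. ∎

### 4.1 Replacement by a Uniform Pair

Let $D_1,\dots,D_t$ be invertible matrices of sizes $s_i\ge1$. Choose $u_i$ independently and uniformly subject to $u_i^*Bu_i\equiv D_i$. Multiply the pairs $(u_i,D_i)$, and apply a uniform base change. Call the resulting law $\Lambda(D_1,\dots,D_t)$.

**Proposition 4.1.** *There is an absolute constant $\theta>0$ with the following property. Put $r=\sum s_i$, $m=\min(r,n)$ and $\delta=(\prod\det D_i)N$. If $r\le2n$ and every $s_i\le\theta m$, then*
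$$\|\Lambda(D_1,\dots,D_t)-\lambda_r^\delta\|=O(q^{-cm}).$$

The hypothesis forces $m\ge1/\theta$. Decreasing $\theta$ preserves the conclusion, so we may assume that $m$ exceeds any given absolute constant.

**Proof.** *The first blocks.* Take an initial segment of the blocks with total size $r_0\in[m/40,m/20]$. For small $\theta$, its blocks have size at most $r_0/500$. Let $D$ be the block diagonal matrix that they form, and put $\delta_0=\det(D)N$. Let $U\le\mathrm{GL}_{r_0}(R)$ be the block upper unitriangular group.

Before the base change, the product is uniform among the pairs with $M\in DU$. By (3.3), $M$ is therefore within $O(q^{-n/4})$ of uniform on $DU$.

Apply Lemma D to $\Gamma=\mathrm{GL}_{r_0}(R)$. Here $U^*=U^-$ and $\Gamma_0=\{P:\det P\in N\}$. If $R$ is a field, Proposition 2.1 bounds the error sum by $q^{-r_0/8}$. In type L, the irreps are tensor products and the summand is multiplicative, so the sum is at most $2q^{1-r_0/8}+q^{-r_0/4}$.

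Thus, after the base change, $M$ is within $O(q^{-cm})$ of uniform on $\{\det M\in\delta_0\}$. By (3.3), the same is true of the $M$-marginal of $\lambda_{r_0}^{\delta_0}$. Under both measures, $u$ is uniform among the solutions of $u^*Bu\equiv M$, given $M$. This proves the proposition for the initial segment.

*One more block.* Let $D$ now denote the next block, of size $s$, and let it bring the total size to $k$. Let $T$ be the Markov kernel that multiplies by this block and then applies a uniform base change. It maps each law $\Lambda$ to the next one, and it contracts $\|\cdot\|$. So it suffices to compare $T\lambda_{k-s}^{\delta'}$ with $\lambda_k^{\delta''}$, where $\delta''=\delta'\det D$.

Fix $(u,M)\in\mathcal P_k$ with $\det M\in\delta''$. We count the matrices $P=(P_1\ v)$ for which $P^*MP$ has lower blocks $0$ and $D$. The conditions are that $v^*Mv=D$ and that $P_1$ is a basis of $\ker(v^*M)$. This kernel is a complement to the image of $v$. Therefore
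$$T\lambda_{k-s}^{\delta'}(u,M)=\frac{\#\{v:v^*Mv=D\}\ |\mathrm{GL}_{k-s}(R)|}{\omega_{k-s}\,|\mathcal P_{k-s}|\ \#\{u':u'^*Bu'\equiv D\}\ |\mathrm{GL}_k(R)|}.$$
Substitute (3.3) and the formulas for $\omega_k$ and $|\mathcal P_k|$. With $v$ uniform on $R^{k\times s}$, this gives
$$\frac{T\lambda_{k-s}^{\delta'}(u,M)}{\lambda_k^{\delta''}(u,M)}=(1+O(q^{-n/4}))\,Q^{s^2}\,\mathbb P(v^*Mv=D).$$

If $M$ has pencil rank at least $k/5$, Lemma 3.4(2) shows that this ratio is $1+O(q^{-k/20})$. Otherwise, the ratio is $O(Q^{s^2})$, and Lemma 3.6 bounds the $\lambda_k^{\delta''}$-mass of such pairs by $20q^{1-ck^2}$.

The total mass of $\lambda_k^{\delta''}$ is at most $20q$, and $s\le40\theta k$. For small $\theta$, it follows that
$$\|T\lambda_{k-s}^{\delta'}-\lambda_k^{\delta''}\|=O(q^{1-k/20}).$$
The values of $k$ are distinct and at least $m/40$, so these errors sum to $O(q^{-cm})$. ∎

**Corollary 4.2.** *Let $y_1,\dots,y_t\in G$ have Wall matrices $D_1,\dots,D_t$ satisfying the hypotheses of Proposition 4.1. Then the law of a product of independent uniform conjugates of the $y_i$ is within $O(q^{-cm})$ of $\nu_r^\delta$.*

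**Proof.** By Witt's theorem, $G$ is transitive on the injective solutions of $u^*Bu\equiv D_i$. In type L, this is the transitivity of $\mathrm{GL}_n(q)$ on pairs consisting of an injection and a surjection with given composite.

So a uniform conjugate of $y_i$ is $g(u_i,D_i)$, with $u_i$ a uniform injective solution. By Corollary 3.5, dropping injectivity costs $O(nq^{6\theta n-n})$ in total. Now apply Lemma 3.2(2) and Proposition 4.1. ∎

### 4.2 Evaluation of the Main Term

In Lemmas 4.3 and 4.5 and Proposition 4.4, $R$ is a field. Assume that $n\ge2/\theta$. Define the *fibres*
$$G(k,\delta)=\{y\in G:\dim\ker(y-1)=k,\ w(y)=\delta\}.$$

**Lemma 4.3.** *Let $k\le n/2$ and $\delta\in R^\times/N$. Let $(u,M)$ be uniform on $\mathcal P_{n-k}$, conditioned on $u$ being injective. Then*
$$\mathbb P(\det M\in\delta)=\omega_n(1+O(q^{-cn})).$$
*Consequently, $|G(k,\delta)|=(1+O(q^{-cn}))\,\omega_n|\mathfrak s_n|/(\gamma_k|\mathfrak s_k|)$.*

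**Proof.** Apply Proposition 4.1 to $n-k$ blocks of size one whose product lies in $\delta$. We compute the probability under $\Lambda$ that $u$ is injective, by exposing the columns in turn. Let $I$ be the span of the columns exposed so far.

If $\dim I\ge3n/4$, then $J$ has rank at least $n/2$ on $I$. Lemma 3.4(1), applied to $I$ and to $R^n$, shows that the next column lies in $I$ with probability $Q^{\dim I-n}(1+O(q^{-n/8}))$. If $\dim I<3n/4$, then this probability and $Q^{\dim I-n}$ are both $O(Q^{1-n/4})$.

So, up to $O(q^{-cn})$, injectivity is as likely under $\Lambda$ as for a uniform $n\times(n-k)$ matrix. The latter probability exceeds $1/4$. Comparing with the $\lambda_{n-k}^\delta$-mass of the same event proves the first claim.

By Lemma 3.2(3), $|G(k,\delta)|=\binom nk_Q|\mathfrak s_{n-k}|\,\mathbb P(\det M\in\delta)$. The second claim follows from
$$\binom nk_Q|\mathfrak s_{n-k}|=\frac{\gamma_n}{\gamma_{n-k}}\cdot\frac{|\mathfrak s_n|}{\gamma_k|\mathfrak s_k|}.\tag{4.1}$$
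∎

**Proposition 4.4 (Main Term).** *Let $y\in G$ with $\operatorname{rank}(y-1)=s$. Put $r=ts=n+b$ and $\delta=w(y)^t$, and suppose that $|b|\le n/10$. Then*
$$\tfrac12\|\nu_r^\delta-\operatorname{Unif}(y^tG^\circ)\|=\Psi(b)+O(q^{-cn}).$$

**Proof.** We express both measures as mixtures of uniform laws on fibres.

*The uniform measure.* By (3.2) and the description of $\Omega_n(q)$, the coset is a union of fibres:

- in type U, it contains one fibre for each $k$;
- in type O, it contains $G(k,\delta)$ for each $k\equiv b\pmod2$;
- in type Sp, it contains every fibre, so there are two for each $k$ if $q$ is odd and one if $q$ is even.

The left side of (4.1) bounds the number of elements with a $k$-dimensional fixed space. So the fibres with $k>n/2$ have total probability $O(q^{-cn^2})$. By Lemma 4.3, the weights of the fibres are within $O(q^{-cn})$ of $p_b^\infty$.

*Reduction of a uniform pair.* Let $(u,M)$ be uniform on $\mathcal P_r$, and put $i=n-\operatorname{rank}u$. Counting matrices by rank gives
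$$\mathbb P(i)=Q^{-i(i+b)}\frac{\gamma_n\gamma_r}{\gamma_{n-i}\gamma_i\gamma_{i+b}}.$$
This is within $O(q^{-cn})$ of the law in Definition B. We may discard the event $\min(i,i+b)>n/20$, which has probability $O(q^{-cn^2})$.

After a base change depending only on $u$, we have $u=(\iota\ 0)$ with $\iota$ injective, and
$$M=\begin{pmatrix}A&Z\\-\eta Z^*&S\end{pmatrix}.$$
Given $u$, the three blocks are independent. They are uniform on $\iota^*B\iota+\mathfrak s_{n-i}$, on all matrices, and on $\mathfrak s_{i+b}$, respectively.

Change basis in $\ker u$ so that $S=\operatorname{diag}(0_j,S_1)$ with $S_1$ invertible, and write $Z=(Z_0\ Z_1)$ accordingly. A further base change fixing $u$ clears $Z_1$. It translates $A$ by an element of $\mathfrak s_{n-i}$ that depends only on $(Z,S)$, so the conditional law of $A$ is unchanged.

If $Z_0$ is not injective, then $M$ is singular. Since $i+j\le n/5$, this has probability $O(q^{-n/2})$. Otherwise, $W=\{x:x^*Z_0=0\}$ is a uniform subspace of codimension $j$. In a basis extending one of $W$,
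$$M=\begin{pmatrix}A_W&\ast&0&0\\ \ast&\ast&Z'&0\\0&-\eta Z'^*&0&0\\0&0&0&S_1\end{pmatrix},\qquad Z'\text{ invertible}.$$
Hence $M$ is invertible exactly when $A_W$ is. In that case,
$$g(u,M)=g(\iota|_W,A_W),\qquad \det M\in\eta^j\det(S_1)\det(A_W)\,N.$$

*The measure $\nu_r^\delta$.* Condition on $(i,S)$ and on $Z_0$ being injective. Up to base change, $(\iota|_W,A_W)$ is then a uniform pair of size $n-i-j$, conditioned on injectivity. By Lemma 4.3, the event $\det M\in\delta$ has probability $\omega_r(1+O(q^{-cn}))$, whatever $(i,S)$ is. On this event, $g(u,M)$ is uniform on
$$G\bigl(i+j,\ \delta\,(\eta^j\det S_1)^{-1}\bigr).$$

This fibre lies in $y^tG^\circ$. In type U, this is because $\overline{\det S_1}=(-1)^{i+b-j}\det S_1$. In type O, it is because $S_1$ has even size and square determinant.

So, up to $O(q^{-cn})$, the measure $\nu_r^\delta$ is a mixture of the same uniform laws, with weights $p_b$. For type Sp with $q$ odd, the sign is multiplied by that of $\delta$, which leaves $p_b^\infty$ unchanged. The fibres are disjoint, so the distance between the mixtures equals the distance between their weights. ∎

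**Lemma 4.5.** *The function $\Psi$ satisfies the tail bounds in Theorem C.*

**Proof.** If $b<0$, then $p_b$ is supported on $k\ge|b|$. As $|\mathfrak s_k|\ge q^{k(k-1)/2}$, this set has $p_b^\infty$-probability $O(q^{-b(b+1)/2})$.

Let $b\ge6$. Then $i=0$ with probability $1-O(q^{-b})$. Let $a_l$ be the proportion of invertible matrices in $\mathfrak s_l$. A uniform element of $\mathfrak s_b$ has nullity $j$ with probability
$$\frac{\gamma_b}{\gamma_{b-j}}\cdot\frac{a_{b-j}}{\gamma_j|\mathfrak s_j|}.$$
We use the classical counts of invertible forms; see [Mac69, FG15].

- For symmetric matrices, and for alternating matrices of even size, $a_l=\prod_{h\le l,\ h\text{ odd}}(1-q^{-h})$. For alternating matrices of odd size, $a_l=0$.
- For skew-Hermitian matrices, $a_l=\prod_{h\le l}(1+(-q)^{-h})$.
- For $q$ odd, each discriminant accounts for a proportion $\frac12+O(q^{-l/2})$ of the invertible symmetric matrices.

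So on $j\le b/2$, the two laws are proportional up to a factor $1+O(q^{-b/4})$. Both give mass $O(q^{-b/4})$ to $j>b/2$. ∎

This completes the proof of Theorem C. We also need the following consequence, in all four types.

**Corollary 4.6.** *Take a class of $G^\circ$ of support $s$ with $1\le s\le\theta n/2$, and let $t_*=\lceil21n/(20s)\rceil$. Then $d_{G^\circ}(t_*)=O(q^{-cn})$.*

**Proof.** Put $r=t_*s$, so that $n/20\le r-n\le n/10$. Only type L is not covered by the above.

For a uniform pair in type L, the first components $u_1$, $(u^*J)_1$ and $M_1$ are independent and uniform. By (3.2), the event $\det M\in\delta$ says that $M_1$ is invertible and that $1-u_1M_1^{-1}(u^*J)_1$ has a prescribed non-zero determinant.

Given that $u_1$ is surjective and $M_1$ is invertible, the last matrix is uniform on all $n\times n$ matrices. The pairs with $u_1$ not surjective have $\lambda_r^\delta$-mass $O(q^{1+n-r})$. So $\nu_r^\delta$ is within $O(q^{-cn})$ of a multiple of the uniform law on a coset of $G^\circ$. Corollary 4.2 finishes the proof. ∎

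## 5 Cutoff for the Projections

We first show that $Z_t$ and $Z_{t+\tau}$ are nearly uncorrelated, by working on the group. We then apply this to the overlap between the law of $Z_t$ and equilibrium.

### 5.1 Loss of Memory Before Equilibrium

**Proposition 5.1 (Decorrelation).** *Let $y\in G$ have $\operatorname{rank}(y-1)=s$, where $1\le s\le\theta n$. Let $Y_t$ be the product of the first $t$ terms of a sequence of independent uniform conjugates of $y$. Suppose that $t,\tau\ge1/\theta$ and $(t+\tau)s\le2n$. Then, for all $f,h:G\to[0,1]$,*
$$\bigl|\operatorname{Cov}\bigl(f(Y_t),h(Y_{t+\tau})\bigr)\bigr|=O\bigl(q^{-cs\min(t,\tau)}\bigr).$$

By conjugacy invariance, it does not matter on which side the new factors are multiplied.

The proof uses the following lemma. Let $E$ range over the free submodules of $R^{r+r'}$ of rank $r$, and let $P_E$ be a basis matrix of $E$. For a function $\phi$ on $\mathcal P_r$ that is invariant under base change, put
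$$\phi_E(u,M)=\phi(uP_E,P_E^*MP_E).$$
Let $\bar\phi$ be the average of $\phi_E$ over $E$. It is a function on $\mathcal P_{r+r'}$.

**Lemma 5.2.** *If $0\le\phi\le1$, then $\mathbb E|\bar\phi-\mathbb E\phi|^2\le q^{-r'}$, where pairs are sampled uniformly.*

**Proof.** The argument is the one that diagonalises the Grassmann and bilinear forms graphs by characters. The coordinates $(u,S)=(u,M-u^*Bu)$ identify $\mathcal P_{r+r'}$ with the additive group $R^{n\times(r+r')}\times\mathfrak s_{r+r'}$.

For any submodule $E$, let $\mathcal K_E$ consist of the $(u,S)$ such that $u$ vanishes on $E$ and $S$ vanishes on $E\times E$. For free $E$ of rank $r$, restriction to $E$ is a surjective homomorphism onto $\mathcal P_r$ with kernel $\mathcal K_E$. So $\phi_E$ is $\mathcal K_E$-invariant and has mean $\mathbb E\phi$.

Choose a basis adapted to both $E$ and $E'$, componentwise in type L. Splitting matrices entry by entry shows that
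$$\mathcal K_{E\cap E'}=\mathcal K_E+\mathcal K_{E'}.$$
Let $\chi$ be a non-trivial character. Since $\mathcal K_0$ is the whole group, the submodules $E$ with $\chi$ trivial on $\mathcal K_E$ have a non-zero vector in common. A uniform $E$ contains a given non-zero vector with probability at most $q^{-r'}$.

Let $\Pi_E$ denote averaging over $\mathcal K_E$. Expanding in characters, every mean-zero $\zeta$ satisfies $\mathbb E_E\|\Pi_E\zeta\|_2^2\le q^{-r'}\|\zeta\|_2^2$. Hence
$$|\langle\bar\phi-\mathbb E\phi,\zeta\rangle|=|\mathbb E_E\langle\phi_E-\mathbb E\phi,\Pi_E\zeta\rangle|\le q^{-r'/2}\|\zeta\|_2.$$
Take $\zeta=\bar\phi-\mathbb E\phi$. ∎

**Proof of Proposition 5.1.** Put $r=ts$, $r'=\tau s$, $\delta=w(y)^t$ and $\delta'=w(y)^\tau$. By Corollary 4.2, up to an admissible error, $\mathbb E[f(Y_t)h(Y_{t+\tau})]$ equals
$$\mathcal I=\sum_{p,p'}\lambda_r^\delta(p)\,\lambda_{r'}^{\delta'}(p')\,f(g(p))\,h(g(pp')).$$
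Define $\phi=f\circ g$ on the pairs of size $r$ with $\det M\in\delta$, and $\phi=0$ on the others.

Apply a uniform base change to $pp'$, which does not alter $g(pp')$. We count the ways in which a given $(u,M)$ with $\det M\in\delta\delta'$ arises. One chooses $E$ on which $M$ has determinant in $\delta$, then a basis of $E$, then a basis of its complement $\{v:v^*MP_E=0\}$. We have
$$\#\{E\}=\frac{|\mathrm{GL}_{r+r'}(R)|}{|\mathrm{GL}_r(R)|\,|\mathrm{GL}_{r'}(R)|\,Q^{rr'}},\qquad|\mathcal P_{r+r'}|=|\mathcal P_r||\mathcal P_{r'}|Q^{rr'}.$$
It follows that, for a uniform pair of size $r+r'$,
$$\mathcal I=\frac1{\omega_r\omega_{r'}}\,\mathbb E\bigl[\bar\phi(u,M)\,h(g(u,M));\ \det M\in\delta\delta'\bigr].$$
By Lemma 5.2, replacing $\bar\phi$ by $\mathbb E\phi=\omega_r\nu_r^\delta(f)$ costs $O(q^{2-r'/2})$. Thus
$$\mathcal I=\frac{\omega_{r+r'}}{\omega_{r'}}\,\nu_r^\delta(f)\,\nu_{r+r'}^{\delta\delta'}(h)+O(q^{2-r'/2}).$$
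The prefactor is $1+O(q^{-r'})$. Corollary 4.2 identifies the other two factors with $\mathbb Ef(Y_t)$ and $\mathbb Eh(Y_{t+\tau})$, up to admissible errors. ∎

### 5.2 Bounding the Window

We quote two results on finite simple groups $H$ of Lie type.

- **Gluck [Glu95].** There is an absolute $\beta<1$ such that $|\chi(g)|\le\beta\chi(1)$ for all $g\ne1$ and all non-trivial irreducible characters $\chi$.
- **Larsen and Tiep [LT24, Theorem 8.1].** The walk on $H$ driven by a non-trivial class $\mathcal C$ has mixing time $O(\log|H|/\log|\mathcal C|)$.

The last ratio is bounded for exceptional groups. For a classical group and a class of support $s$, it is $O(n/s)$; see [LT24, §6].

**Proof of Theorem A.** If $H$ is exceptional, or if $s>\theta n/2$, the walk on $H$ mixes in $O(1)$ steps. Submultiplicativity then gives $d_X(t)\le Ce^{-ct}$, which suffices.

Otherwise, $H=G^\circ/Z(G^\circ)$ and $s\le\theta n/2$. Pull $K$ back to $G^\circ$. By Lemma 3.3, we may write $Z_t=\lambda^tY_tK$, with $Y_t$ as in Proposition 5.1.

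Suppose first that $t+\tau\ge t_*$. Since $t_*\le2n$, Corollary 4.6 and submultiplicativity give
$$d_X(t+\tau)\le\bigl(2d_{G^\circ}(t_*)\bigr)^{\lfloor(t+\tau)/t_*\rfloor}\le e^{-c(t+\tau)}.$$

Now suppose that $t+\tau<t_*$. As $1-d_X$ is non-decreasing, we may replace $(t,\tau)$ by $(t+\lfloor\tau/2\rfloor,\lceil\tau/2\rceil)$. Bounded values of $\tau$ are absorbed by the constant $C$. It therefore suffices to prove, for $t,\tau\ge1/\theta$, that
$$(1-d_X(t))\,d_X(t+\tau)\le Ce^{-c\min(t,\tau)}.\tag{5.1}$$

Let $\mu_t$ be the law of $Z_t$, let $\pi$ be uniform on $X$, and let $\mathsf P$ be the transition matrix. Put $f=\min(1,\pi/\mu_t)$, with $f=1$ where $\mu_t=0$. Then $\mathbb Ef(Z_t)=1-d_X(t)$. For $A\subseteq X$, Proposition 5.1 gives
$$\mathbb E[f(Z_t);\,Z_{t+\tau}\in A]=(1-d_X(t))\,\mu_{t+\tau}(A)+O(e^{-c\min(t,\tau)}).$$

The same expectation equals $\langle\tilde f,\mathsf P^\tau\mathbf 1_A\rangle_\pi$, where $\tilde f=\min(1,\mu_t/\pi)$. This function takes values in $[0,1]$ and has $\pi$-mean $1-d_X(t)$. The operator $\mathsf P$ acts on each isotypic component of $L^2(X)$ by a character ratio. By Gluck's bound, it has norm at most $\beta$ on mean-zero functions. So
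$$\mathbb E[f(Z_t);\,Z_{t+\tau}\in A]=(1-d_X(t))\,\pi(A)+O(\beta^\tau).$$
Subtracting the two expressions and maximising over $A$ proves (5.1).

Finally, take $t=t_{\rm mix}(1-\varepsilon)$ in the main inequality. Then $d_X(t+\tau)\le Ce^{-c\tau}/\varepsilon$, which gives the bound on the window. ∎

### 5.3 Comparison of Classes

**Proof of Theorem B.** Let $\mathcal C$ and $\mathcal C'$ be classes of supports $s,s'\le\theta n/2$, represented by $y$ and $y'$ as in Lemma 3.3. We claim that
$$s'\,t_{\rm mix}^{\mathcal C'}\le s\,t_{\rm mix}^{\mathcal C}+O(\max(s,s')).\tag{5.2}$$

Put $t=t_{\rm mix}^{\mathcal C}$. Corollary 4.6 gives $ts\le11n/10$. Let $t'$ be the least integer with
$$t's'>ts\qquad\text{and}\qquad t's'\ge\max(s,s')/\theta.$$
Then $t's'\le2n$, and $t's'\le ts+O(\max(s,s'))$.

Multiply a product of $t$ uniform conjugates of $y$ by $t's'-ts$ further uniform conjugates of elements whose Wall matrices have size one. By Corollary 3.5, these Wall matrices can be chosen freely. Choose them so that the total determinant class is $w(y')^{t'}$.

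Consider the distance, after projection to $G/K$, between a product and the uniform law on its $G^\circ$-coset. The extra factors cannot increase this distance, so it is at most $1/4$ for the extended product.

By Corollary 4.2, the extended product and a product of $t'$ conjugates of $y'$ are close to the same measure. For small $\theta$, they are within $1/4$ of each other in total variation. In particular, they lie in the same coset. Hence $d_X^{\mathcal C'}(t')\le1/2$. Theorem A gives $t_{\rm mix}^{\mathcal C'}\le t'+O(1)$, which proves (5.2).

If $n<4/\theta$, all mixing times are bounded, and we take $r_X=0$. Otherwise, let $\mathcal C_0$ be a class of long root elements, whose support is $s_0\le2$. Set $r_X=s_0\,t_{\rm mix}^{\mathcal C_0}\le2n$.

For $s\le\theta n/2$, apply (5.2) in both directions to $\mathcal C$ and $\mathcal C_0$. This gives $|s\,t_{\rm mix}^{\mathcal C}-r_X|=O(s)$. For $s>\theta n/2$, both $t_{\rm mix}^{\mathcal C}$ and $r_X/s$ are bounded. ∎
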